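\documentclass[reqno,12pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Per}{\mathsf{P}}
\newcommand{\Tal}{\mathsf{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Rem}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title{On sets of finite perimeter in product spaces:\\
critical noise sensitivity and convergence to halfspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study Boolean functions with noise sensitivity $O(\sqrt\delta)$, the discrete counterpart of sets of finite perimeter, and prove that at most scales they blow up to halfspaces whose threshold depends on boundedly many coordinates. If Talagrand's boundary is bounded, the blow-ups are ordinary halfspaces at all but boundedly many scales. The bounds do not depend on the dimension, and a two-point version holds in every product space.
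\end{abstract}

\section{Introduction}

The theory of sets of finite perimeter goes back to De~Giorgi, who defined the perimeter by means of the heat kernel \cite{DG1} and proved that such sets look like halfspaces on small scales \cite{DG2}. For Gaussian measures in infinite dimensions the theory was founded by Fukushima and Hino \cite{FH}. Building on \cite{AF}, Ambrosio, Figalli and Runa \cite{AFR} obtained the blow-up theorem in this setting: if $E$ has finite perimeter in a Wiener space $(X,\gamma)$, then
\begin{equation}\label{eq:AFR}
\lim_{\delta\downarrow0}\int_X\Bigl\|\chi_E\bigl(\sqrt{1-\delta}\,x+\sqrt\delta\,\cdot\,\bigr)-\chi_{S(x)}\Bigr\|_{L^1(\gamma)}\,d|D_\gamma\chi_E|(x)=0
\end{equation}
for suitable halfspaces $S(x)$. Their proof applies De~Giorgi's theorem to finite-dimensional sections of $E$.

It is natural to ask whether this phenomenon needs Euclidean sections at all, or whether independence of the coordinates is enough. The test case is the cube $Q_S=\{-1,1\}^S$, with $S$ finite and the uniform measure. Let $f:Q_S\to\{0,1\}$ be a Boolean function. Choose $A\subset S$ by including each coordinate independently with probability $\delta$, choose $x\in Q_S$ uniformly, and set
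$$
f_{A,x}(y):=f(y,x_{S\setminus A}),\qquad y\in Q_A.
$$
We denote this \emph{random restriction} by $f_\delta$. It is the discrete blow-up at scale $\delta$: for functions of normalized sums of many bits, the central limit theorem turns it into the rescaling in \eqref{eq:AFR}. We define
\begin{equation}\label{eq:per}
V_f(\delta):=\E\Var(f_\delta),\qquad
\Per(f):=\sup_{0<\delta\le1}\frac{V_f(\delta)}{\sqrt\delta}.
\end{equation}
Here $2V_f(\delta)$ is the noise sensitivity, that is, the probability that $f$ changes when each coordinate is resampled with probability $\delta$. Sets of finite Gaussian perimeter have noise sensitivity $O(\sqrt\delta)$ \cite[Lemma~2.3]{AFR}, and we regard $\Per(f)$ as the perimeter of $\{f=1\}$. In Fourier terms, $\Per(f)$ is comparable to $\sup_k\sqrt k\sum_{|U|\ge k}\hat f(U)^2$.

The rate $\sqrt\delta$ is the critical one in the analysis of Boolean functions. Halfspaces have bounded perimeter by a theorem of Peres \cite{Per}, which sharpens \cite{BKS}. So do functions of boundedly many halfspaces \cite{KOS} and, by the recent solution of the asymptotic Gotsman--Linial conjecture \cite{OAI} (see also \cite{CSTVZ}), polynomial threshold functions of bounded degree. Below this rate the structure is known: by Bourgain's theorem \cite{Bou}, in the sharp form of Kindler, Kirshner and O'Donnell \cite{KKO}, a function whose Fourier tail is $o(k^{-1/2})$ is close to a \emph{junta}, a function of boundedly many coordinates. At the critical rate, the closest result we know is due to Mossel and Neeman \cite{MN}. They showed that a noise stable function may be uncorrelated with every halfspace, but that with non-negligible probability a random restriction of it is \emph{correlated} with one.

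In this paper we determine the local structure at the critical rate. Let $\mathcal H_J$ be the class of halfspaces with a junta as threshold,
$$
y\mapsto\one\Bigl\{\sum_{i\notin K}a_iy_i>h(y_K)\Bigr\},\qquad |K|\le J,\quad h:Q_K\to\R,
$$
and let $\beta_J(g)$ be the $L^1$ distance of $g$ from $\mathcal H_J$ (see Section~\ref{sec:half}). Throughout, $c$ and $C$ denote positive universal constants.

\begin{theorem}\label{main}
For every Boolean function $f$ and all $\delta_0\in(0,1]$, $N\ge1$, $J\ge2$,
\begin{equation}\label{eq:main}
\frac1N\int_{\delta_0e^{-N}}^{\delta_0}\frac{\E\,\beta_J(f_\delta)}{\sqrt\delta}\,\frac{d\delta}\delta
\le C\Bigl(N^{-1/8}+(\log J)^{-1/29}\Bigr)\Per(f).
\end{equation}
\end{theorem}

To compare this with \eqref{eq:AFR}, weight the law of $f_\delta$ by $\Var(f_\delta)/\sqrt\delta$. This gives a measure $\sigma_\delta$ of mass at most $\Per(f)$, carried by the restrictions that meet the boundary, and it plays the role of $|D_\gamma\chi_E|$. The integrand in \eqref{eq:main} is
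$$
\int\frac{\beta_J(g)}{\Var(g)}\,d\sigma_\delta(g).
$$
Thus, in any long range of scales, at most scales and outside a set of small boundary measure, the blow-up differs from an element of $\mathcal H_J$ by a small fraction of its variance. Theorem~\ref{main} is a local converse to Peres's theorem, and an inverse theorem for Bourgain's.

The new features of the statement cannot be removed. We show in Section~\ref{sec:ex} that $\mathcal H_J$ cannot be replaced by the union of the halfspaces and the juntas. We also show that the term $(\log J)^{-1/29}$ cannot be replaced by $o(1/\log J)$, and that the theorem fails for every exponent smaller than $1/2$. The exponents $1/8$ and $1/29$ are not claimed to be optimal.

The junta disappears if we use the other natural notion of perimeter, Talagrand's boundary \cite{Tal}
$$
\Tal(f):=\E\sqrt{s_f},
$$
where $s_f(x)$ is the number of neighbours of $x$ at which $f$ differs from $f(x)$. One has $\Per(f)\le\Tal(f)$. Friedgut \cite{Fri} proved that a bound on $\E s_f$ forces $f$ to be close to a junta. Eldan, Kindler, Lifshitz and Minzer \cite{EKLM} extended this to $\E s_f^p$ for all $p>1/2$, and majority shows that it fails for $p=1/2$. At this endpoint we obtain De~Giorgi's theorem in its usual form.

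\begin{theorem}\label{main2}
For every Boolean function $f$ and every $\eps\in(0,1/2)$, the set of $\delta\in(0,1]$ such that
$$
\E\,\beta_0(f_\delta)>\eps\sqrt\delta\,\Tal(f)
$$
has measure at most $\exp(C\eps^{-29})$ with respect to $d\delta/\delta$. Here $\beta_0$ is the distance from the ordinary halfspaces.
\end{theorem}

Both results extend to arbitrary product spaces, provided that the blow-up keeps two random values of each free coordinate (Theorem~\ref{main3}).

The proofs rest on a monotonicity formula for the barycenter of $f_\delta$, measured in a norm that ignores its largest coordinates. The defect in this formula controls $\beta_J$. The ingredients are Bobkov's isoperimetric inequality \cite{Bob}, the hypercontractive argument of \cite{Fri} for discarding coordinates of small influence, and the stability of halfspaces among sets with large barycenter, familiar from Gaussian isoperimetry \cite{Eld,BBJ}. The use of the degree-one part of random restrictions to estimate tails and boundaries comes from \cite{Bou,KKO,MN,EKLM}. Neither De~Giorgi's theorem nor \eqref{eq:AFR} is used.

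\section{Preliminary results}

We write $|v|$ and $|v|_\infty$ for the Euclidean and the maximum norm of $v\in\R^S$, and $v_A$ for its restriction to $A\subset S$. We set $L_v(y):=\sum_iv_iy_i$. For a Boolean function $g$ we put $\mu(g):=\min\{\E g,1-\E g\}$, so that
$$
\tfrac12\mu(g)\le\Var(g)\le\mu(g).
$$
We denote by $Z$ a standard Gaussian variable, with density $\varphi$ and distribution function $\Phi$. The Gaussian isoperimetric profile $I:=\varphi\circ\Phi^{-1}$ is concave on $[0,1]$ and symmetric about $1/2$. It vanishes at the endpoints, so $I(m)\ge\sqrt{2/\pi}\,\min\{m,1-m\}$.

\subsection{The noise semigroup}

Every $g:Q_S\to\R$ has a Fourier expansion $g=\sum_{U\subset S}\hat g(U)\prod_{i\in U}y_i$. The operator $T_\rho$ multiplies $\hat g(U)$ by $\rho^{|U|}$. Equivalently, $T_{1-t}$ averages over the resampling of each coordinate with probability $t$.

The derivative $\partial_ig$ is half the difference of the values of $g$ at $y_i=1$ and at $y_i=-1$. The \emph{barycenter} of $g$ is
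$$
b(g):=\E\nabla g=(\hat g(\{i\}))_{i\in S},\qquad\text{so that}\qquad\langle b(g),v\rangle=\E[gL_v].
$$
For Boolean $g$ we have $|b(g)|\le1$ and $|\nabla g|=\frac12\sqrt{s_g}$.

The next proposition lists the results that we quote. Part (a) is the hypercontractive inequality \cite[Chapter~9]{OD}, (b) is due to Bobkov \cite{Bob}, and (c) is the Berry--Esseen theorem in its $L^1$ and $L^\infty$ forms \cite{CGS}. Part (d) combines \cite{Per} and \cite{GL} (see also \cite[Chapter~5]{OD}); it is not needed for the proofs of the main theorems.

\begin{proposition}\label{prop:known}
The following statements hold.
\begin{itemize}
\item[(a)] For $t\in(0,1)$ and $w:Q_S\to\R$,
$$\|T_{\sqrt{1-t}}\,w\|_2\le\|w\|_{2-t},\qquad\|T_{\sqrt{1-t}}\,w\|_{2+t}\le\|w\|_2.$$
\item[(b)] For $u:Q_S\to[0,1]$ we have $I(\E u)\le\E\sqrt{I(u)^2+|\nabla u|^2}$.
\item[(c)] There is a universal $C_0$ such that, for $v\ne0$, the function $e(r):=|\Prob(L_v\le r)-\Phi(r/|v|)|$ satisfies
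$$\int_\R e(r)\,dr\le C_0|v|_\infty,\qquad\sup_re(r)\le C_0|v|_\infty/|v|.$$
\item[(d)] Every halfspace $H=\one\{L_a>h\}$ satisfies $\Per(H)\le C$ and
$$(\E H-\tfrac12)^2+|b(H)|^2\ge\tfrac18.$$
\end{itemize}
\end{proposition}

\subsection{Factorization of $V$ and of the gradient}

Let $g$ be Boolean. The definition \eqref{eq:per} gives
\begin{equation}\label{eq:VF}
V_g(t)=\sum_U\bigl(1-(1-t)^{|U|}\bigr)\hat g(U)^2=\E g-\E[g\,T_{1-t}g]=\tfrac12\|g-T_{1-t}g\|_1.
\end{equation}
The comparison of $\Per$ with the Fourier tails follows from the first identity, since $1-(1-t)^k$ is comparable to $\min\{1,tk\}$.

A restriction at scale $t$ of $g_\delta$ has the same law as $g_{\delta t}$. Hence
\begin{equation}\label{eq:semi}
\E V_{g_\delta}(t)=V_g(\delta t).
\end{equation}
For $K\subset S$ and $z\in Q_K$, we denote by $g^z$ the section of $g$ obtained by setting $y_K=z$. By concavity and by \eqref{eq:VF},
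\begin{equation}\label{eq:fibres}
\E_z\,\mu(g^z)\le\mu(g),\qquad
\E_zV_{g^z}(t)=\sum_U\bigl(1-(1-t)^{|U\setminus K|}\bigr)\hat g(U)^2\le V_g(t).
\end{equation}

Now let $A\subset S$ contain each coordinate independently with probability $t$. For $i\in A$, the component $b_i(g_{A,x})$ is the average of $\partial_ig$ over the coordinates in $A$, the others being equal to those of $x$. Since $\partial_ig$ does not depend on the $i$-th coordinate, we get
\begin{equation}\label{eq:grad}
\E_A\bigl[\one_{\{i\in A\}}\,b_i(g_{A,x})\bigr]=t\,T_{1-t}\partial_ig(x),
\qquad
\E_x\,b(g_{A,x})=b(g)_A.
\end{equation}

\begin{lemma}\label{lem:sample}
For $A$ as above and any fixed $v\in\R^S$,
$$\E_A\bigl|\,|v_A|-\sqrt t\,|v|\,\bigr|\le|v|_\infty.$$
\end{lemma}
\begin{proof}
We may assume $v\neq0$. The variable $|v_A|^2$ has mean $t|v|^2$ and variance at most $t\sum_iv_i^4\le t|v|^2|v|_\infty^2$. It remains to use
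\[
\bigl|\,|v_A|-\sqrt t\,|v|\,\bigr|\le\frac{\bigl|\,|v_A|^2-t|v|^2\bigr|}{\sqrt t\,|v|}.\qedhere
\]
\end{proof}

The following two standard estimates deal with sets of small measure.

\begin{lemma}\label{lem:small}
Let $g$ be Boolean.
\begin{itemize}
\item[(a)] If $t\in(0,1)$ and $\mu(g)\le4^{-1/t}$, then $\mu(g)\le2V_g(t)$.
\item[(b)] If $\Lambda\ge1$, $\eta=e^{-\Lambda^2/2}$ and $m\in[0,1]$, then
$$|b(g)|\le\Lambda\mu(g)+\eta,\qquad I(m)\le\Lambda\min\{m,1-m\}+\eta.$$
\end{itemize}
\end{lemma}
\begin{proof}
Replacing $g$ by $1-g$, we may assume $\E g=\mu(g)=:\mu$. By \eqref{eq:VF} and Proposition~\ref{prop:known}(a),
$$
V_g(t)=\mu-\|T_{\sqrt{1-t}}\,g\|_2^2\ge\mu-\mu^{2/(2-t)}\ge\mu(1-\mu^{t/2}),
$$
which proves (a). If $|v|=1$, then Hoeffding's inequality gives
$$
\E[gL_v]\le\Lambda\mu+\E(L_v-\Lambda)_+\le\Lambda\mu+\int_\Lambda^\infty e^{-r^2/2}\,dr\le\Lambda\mu+\eta.
$$
The same computation applies to $I(m)=\E[Z\one_{\{Z>s\}}]$, where $\Phi(-s)=m\le1/2$.
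\end{proof}

\subsection{The truncated barycenter and an isoperimetric inequality}

In Gauss space the barycenter of a set of measure $m$ has length at most $I(m)$. On the cube this fails, because a single coordinate may be too influential. We therefore test only against directions that are spread out.

\begin{definition}
For $\tau>0$ and a Boolean function $g$ we set
$$
\F_\tau(g):=\max\bigl\{\langle b(g),v\rangle:\ |v|\le1,\ |v|_\infty\le\tau\bigr\}.
$$
\end{definition}

If $0<|b(g)|_\infty\le\tau|b(g)|$, the vector $b(g)/|b(g)|$ is admissible. Hence, in all cases,
\begin{equation}\label{eq:Fb}
\bigl(|b(g)|-|b(g)|_\infty/\tau\bigr)_+\le\F_\tau(g)\le|b(g)|\le1.
\end{equation}

The next lemma is an isoperimetric inequality in which the perimeter is replaced by $t^{-1/2}\E\F_\tau(g_t)$. This quantity does not see the influential coordinates, so we have to condition on them.

\begin{lemma}\label{lem:iso}
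Let $t\in(0,1/2]$ and $\Lambda\ge1$. Assume that $\eta:=e^{-\Lambda^2/2}\le t$ and $0<\tau\le\eta\sqrt t$. For every Boolean function $g$ on $Q_S$ there is $K\subset S$, with $|K|\le\tau^{-2}\eta^{-9/t}$, such that
\begin{equation}\label{eq:iso}
\E_{z\in Q_K}I(\E g^z)\le\frac1{\sqrt t}\,\E\F_\tau(g_t)+2\Lambda V_g(t)+4\eta.
\end{equation}
\end{lemma}

\begin{proof}
Set
$$
u:=T_{1-t}g,\qquad w_i:=T_{\sqrt{1-t}}\,\partial_ig,\qquad D_i:=T_{1-t}\partial_ig=T_{\sqrt{1-t}}\,w_i.
$$
Then $\partial_iu=(1-t)D_i$. Since $kt(1-t)^{k-1}\le1$ for all $k\geq 1$,
\begin{equation}\label{eq:inf}
\sum_i\|w_i\|_2^2=\sum_{U\ne\emptyset}|U|(1-t)^{|U|-1}\hat g(U)^2\le\frac1t.
\end{equation}
We define
$$
\alpha:=\tau\eta^{4/t},\qquad\lambda:=\tau\eta\sqrt t,\qquad K:=\{i:\ \|w_i\|_2>\alpha\}.
$$
By \eqref{eq:inf} and $\eta\le t$ we have $|K|\le1/(t\alpha^2)\le\tau^{-2}\eta^{-9/t}$.

We first apply Bobkov's inequality to the sections of $u$. Let $m(z):=\E g^z$. Then $\E u^z=T_{1-t}m(z)$, so the concavity of $I$ gives $\E_zI(m(z))\le\E_zI(\E u^z)$. By Proposition~\ref{prop:known}(b),
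$$
\E_zI(m(z))\le\E I(u)+\E|D_{S\setminus K}|.
$$
Since $\min\{u,1-u\}\le|u-g|$, Lemma~\ref{lem:small}(b) and \eqref{eq:VF} give $\E I(u)\le2\Lambda V_g(t)+\eta$. Therefore
\begin{equation}\label{eq:iso1}
\E_zI(m(z))\le\E|D_{S\setminus K}|+2\Lambda V_g(t)+\eta.
\end{equation}

Next we remove the large values of the gradient. Let $D_i':=D_i\one_{\{|D_i|\le\lambda\}}$ for $i\notin K$, and $D_i':=0$ for $i\in K$. By Proposition~\ref{prop:known}(a) and \eqref{eq:inf},
$$
\sum_{i\notin K}\E(D_i-D_i')^2\le\lambda^{-t}\sum_{i\notin K}\|D_i\|_{2+t}^{2+t}
\le\lambda^{-t}\sum_{i\notin K}\|w_i\|_2^{2+t}\le\frac1t\Bigl(\frac\alpha\lambda\Bigr)^t\le\eta^2.
$$
In the last step we used $t\ge\eta$ and $\alpha/\lambda\le\eta^{4/t-3/2}\le\eta^{3/t}$.

Define $v(x):=D'(x)/|D'(x)|$ where $|D'(x)|>\eta$, and $v(x):=0$ elsewhere. Then $|v|\le1$ and $|v|_\infty\le\lambda/\eta=\tau\sqrt t$. Moreover $\langle v,D\rangle=\langle v,D'\rangle\ge|D'|-\eta$. Hence
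\begin{equation}\label{eq:iso2}
\E|D_{S\setminus K}|\le\E|D'|+\eta\le\E\langle v,D\rangle+2\eta.
\end{equation}

Finally we use $v(x)$ as a test direction for the restrictions based at $x$. Since $v(x)$ does not depend on $A$, the first identity in \eqref{eq:grad} gives
$$
\langle v(x),D(x)\rangle=\frac1t\,\E_A\langle v(x)_A,b(g_{A,x})\rangle.
$$
The vector $v(x)_A/\max\{|v(x)_A|,\sqrt t\}$ is admissible in the definition of $\F_\tau(g_{A,x})$. As $0\le\F_\tau\le1$, it follows that
$$
\langle v(x)_A,b(g_{A,x})\rangle\le\sqrt t\,\F_\tau(g_{A,x})+\bigl(|v(x)_A|-\sqrt t\bigr)_+.
$$
By Lemma~\ref{lem:sample}, the mean in $A$ of the last term is at most $|v(x)|_\infty\le\tau\sqrt t$. Thus
$$
\E\langle v,D\rangle\le\frac1{\sqrt t}\,\E\F_\tau(g_t)+\frac\tau{\sqrt t}\le\frac1{\sqrt t}\,\E\F_\tau(g_t)+\eta.
$$
Together with \eqref{eq:iso1} and \eqref{eq:iso2}, this proves \eqref{eq:iso}.
\end{proof}

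\subsection{Halfspaces}\label{sec:half}

\begin{definition}
For $J\ge0$, the class $\mathcal H_J$ consists of the functions $\one\{L_a(y)>h(y_K)\}$ on $Q_S$, where $K\subset S$, $|K|\le J$, $a_K=0$, and $h:Q_K\to\R$ is arbitrary. For a Boolean function $g$ we set
$$\beta_J(g):=\min_{H\in\mathcal H_J}\|g-H\|_1.$$
\end{definition}

The class $\mathcal H_0$ consists of the halfspaces, including the constants. In particular $\beta_J(g)\le\beta_0(g)\le\mu(g)$. The class $\mathcal H_J$ contains $\mathcal H_0$ and all Boolean functions of $J$ coordinates. Its elements satisfy $V_H(\delta)\le C\sqrt\delta+\min\{1,J\delta\}$ by Proposition~\ref{prop:known}(d), so they have bounded perimeter.

We now show that the left-hand side of \eqref{eq:iso} dominates $\F_\tau(g)$, and that near equality forces $g$ to be close to $\mathcal H_{|K|}$. All sections are tested against the same linear form. This is why only the threshold depends on $z$.

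\begin{lemma}\label{lem:stab}
Let $\eps\in(0,1/2]$ and $\tau>0$. For every Boolean function $g$ on $Q_S$ and every $K\subset S$,
\begin{multline}\label{eq:stab}
\F_\tau(g)+c\,\eps^2\beta_{|K|}(g)\le\E_{z\in Q_K}I(\E g^z)\\
+C\Bigl(\tau\bigl(1+\sqrt{|K|}\bigr)+\eps^3\mu(g)+\eps^2V_g(\eps^2)\Bigr).
\end{multline}
\end{lemma}

\begin{proof}
Take a maximizer in the definition of $\F_\tau(g)$, and let $v$ be obtained from it by setting the coordinates in $K$ equal to zero. Write $L:=L_v$ and $\sigma:=|v|\le1$. Since $|b(g)|\le1$,
\begin{equation}\label{eq:stab0}
\E_z\,\E[g^zL]=\langle b(g),v\rangle\ge\F_\tau(g)-\tau\sqrt{|K|}.
\end{equation}
Fix $z$ and put
$$G:=g^z,\qquad m:=\E G,\qquad\Delta:=I(m)-\E[GL]+C_0\tau.$$
We claim that $\Delta\ge0$, and that there is $h=h(z)\in\R$ with
\begin{equation}\label{eq:claim}
\eps^2\|G-\one\{L>h\}\|_1\le C\bigl(\Delta+\tau+\eps^3\mu(G)+\eps^2V_G(\eps^2)\bigr).
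\end{equation}
Averaging \eqref{eq:claim} in $z$ and using \eqref{eq:stab0} and \eqref{eq:fibres}, we then obtain \eqref{eq:stab}.

The claim is obvious if $G$ is constant. Otherwise choose $s$ with $\Phi(-s)=m$, so that $I(m)=\varphi(s)=\E(Z-s)_++sm$. The $L^1$ bound in Proposition~\ref{prop:known}(c) gives $\E(L-\sigma s)_+\le\sigma\E(Z-s)_++C_0\tau$, and this is trivially true if $\sigma=0$. Therefore
\begin{align}
\E\bigl[\,|G-\one\{L>\sigma s\}|\,|L-\sigma s|\,\bigr]
&=\E(L-\sigma s)_+-\E[G(L-\sigma s)]\notag\\
&\le\sigma I(m)-\E[GL]+C_0\tau\notag\\
&=\Delta-(1-\sigma)I(m).\label{eq:bath}
\end{align}
In particular $\Delta\ge(1-\sigma)I(m)\ge0$.

If $\sigma<1/2$, then $\mu(G)\le CI(m)\le C\Delta$. If $\mu(G)\le4^{-1/\eps^2}$, then $\mu(G)\le2V_G(\eps^2)$ by Lemma~\ref{lem:small}(a). In both cases \eqref{eq:claim} holds with $h$ chosen so that $\one\{L>h\}$ is the constant closest to $G$.

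It remains to consider $\sigma\ge1/2$ and $\mu(G)>4^{-1/\eps^2}$. From $\mu(G)=\Phi(-|s|)\le e^{-s^2/2}$ we get $|s|\le2/\eps$. The usual bound on Mills' ratio then gives $\varphi(s)\le(1+|s|)\mu(G)\le3\mu(G)/\eps$. By the $L^\infty$ bound in Proposition~\ref{prop:known}(c),
$$
\Prob\bigl(|L-\sigma s|\le\sigma\eps^2\bigr)\le2\eps^2\varphi(s)e^{|s|\eps^2}+C\tau\le C\bigl(\eps\mu(G)+\tau\bigr).
$$
Outside this event $|L-\sigma s|\ge\eps^2/2$. So \eqref{eq:bath} yields
$$
\|G-\one\{L>\sigma s\}\|_1\le2\eps^{-2}\Delta+C\bigl(\eps\mu(G)+\tau\bigr),
$$
which implies \eqref{eq:claim} with $h=\sigma s$.
\end{proof}

\section{Convergence to halfspaces}

We now prove the theorems stated in the introduction. With product spaces in mind, we allow $f$ to be a \emph{random} Boolean function on $Q_S$, independent of the restrictions. All expectations, including those defining $V_f$, $\Per(f)$ and $\Tal(f)$, are then taken also over $f$. The letter $g$ always denotes a fixed Boolean function.

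\subsection{The monotonicity formula}\label{sec:mono}

Fix $\eps\in(0,1/2]$ and set
\begin{gather*}
M:=\lceil\eps^{-7}\rceil,\qquad t:=M^{-2},\qquad\eta:=t^{2M+1},\qquad\Lambda:=\sqrt{2\log(1/\eta)},\\
J_\eps:=\eta^{-(12M+9)/t},\qquad\tau_j:=\eta^{6(M+1-j)/t},\qquad\theta_j:=t^{M+j}\qquad(0\le j\le M).
\end{gather*}
Since $\Lambda^2\le CM\log M$, we have
\begin{equation}\label{eq:par}
\Lambda\sqrt t=\frac\Lambda M\le C\eps^3,\qquad\log J_\eps\le C\eps^{-29},\qquad M\log\frac1t\le C\eps^{-8}.
\end{equation}
Moreover, for $0\le j\le M$,
\begin{equation}\label{eq:par2}
\eta\le t\theta_j\le\eps^3\theta_j,\qquad\theta_j\le4^{-1/\eps^2}.
\end{equation}
We collect the error terms in
$$
\Rem(g):=\Lambda V_g(t)+\eps^3\Var(g)+\eps^2V_g(\eps^2).
$$
By \eqref{eq:semi} and \eqref{eq:par},
\begin{equation}\label{eq:rem}
\E\,\Rem(f_\delta)\le C\eps^3\sqrt\delta\,\Per(f)\qquad\text{for all }\delta\in(0,1].
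\end{equation}

Let $0\le j<M$. Since $\tau_{j+1}\le\eta^{6/t}\le\eta\sqrt t$, we can apply Lemma~\ref{lem:iso} with $\tau=\tau_{j+1}$. The resulting set $K$ satisfies
$$
|K|\le\tau_1^{-2}\eta^{-9/t}=J_\eps,\qquad
\tau_j\sqrt{|K|}\le\frac{\tau_j}{\tau_{j+1}}\,\eta^{-9/(2t)}\le\eta.
$$
We apply Lemma~\ref{lem:stab} with this $K$ and with $\tau=\tau_j\le\eta$. The two lemmas together give, for every Boolean $g$,
\begin{equation}\label{eq:step}
\F_{\tau_j}(g)+c\,\eps^2\beta_{J_\eps}(g)\le\frac1{\sqrt t}\,\E\F_{\tau_{j+1}}(g_t)+C\bigl(\Rem(g)+\eta\bigr).
\end{equation}

The additive error $\eta$ is not acceptable, because we are going to divide by $\sqrt\delta$ with $\delta$ arbitrarily small. To remove it we discard the functions that are almost constant, and set
$$
\Psi_j(g):=\F_{\tau_j}(g)\,\one\{\mu(g)>\theta_j\}.
$$

\begin{proposition}\label{prop:mono}
For $0\le j<M$ and every Boolean function $g$,
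\begin{equation}\label{eq:mono}
\Psi_j(g)+c\,\eps^2\beta_{J_\eps}(g)\le\frac1{\sqrt t}\,\E\Psi_{j+1}(g_t)+C\Rem(g).
\end{equation}
Furthermore, $\Psi_M(g)\le4\Lambda\Var(g)$.
\end{proposition}

\begin{proof}
Suppose first that $\mu(g)\le\theta_j$. Then $\Psi_j(g)=0$. By \eqref{eq:par2} and Lemma~\ref{lem:small}(a),
\begin{equation}\label{eq:tiny}
\eps^2\beta_{J_\eps}(g)\le\eps^2\mu(g)\le2\eps^2V_g(\eps^2)\le2\Rem(g),
\end{equation}
so \eqref{eq:mono} holds.

Suppose now that $\mu(g)>\theta_j$. By \eqref{eq:Fb} and Lemma~\ref{lem:small}(b), every Boolean function $G$ satisfies
$$
\F_{\tau_{j+1}}(G)\le\Psi_{j+1}(G)+\Lambda\theta_{j+1}+\eta\le\Psi_{j+1}(G)+2\Lambda t\theta_j.
$$
We insert this in \eqref{eq:step}, with $G=g_t$. By \eqref{eq:par} and \eqref{eq:par2}, the remaining error is
$$2\Lambda\sqrt t\,\theta_j+C\eta\le C\eps^3\mu(g)\le C\Rem(g).$$
This proves \eqref{eq:mono}.

Finally, if $\Psi_M(g)\ne0$, then $\eta\le\theta_M<\mu(g)$. Hence Lemma~\ref{lem:small}(b) gives $\Psi_M(g)\le(\Lambda+1)\mu(g)\le4\Lambda\Var(g)$.
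\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Write $\xi(\delta):=\E\beta_{J_\eps}(f_\delta)/\sqrt\delta$. Given $\delta\in(0,1]$, set
$$
\delta_j:=\delta t^j,\qquad a_j:=\frac{\E\Psi_j(f_{\delta_j})}{\sqrt{\delta_j}}.
$$
We apply \eqref{eq:mono} to $g=f_{\delta_j}$, take expectations and divide by $\sqrt{\delta_j}$. By \eqref{eq:rem},
$$
a_j+c\,\eps^2\xi(\delta_j)\le a_{j+1}+C\eps^3\Per(f),\qquad0\le j<M.
$$
We have $a_0\ge0$. By Proposition~\ref{prop:mono} and \eqref{eq:par}, $a_M\le4\Lambda\Per(f)\le CM\eps^3\Per(f)$. Summing in $j$ we obtain
$$
\sum_{j=0}^{M-1}\xi(\delta t^j)\le CM\eps\,\Per(f).
$$
We integrate over $\delta\in[\delta_0t,\delta_0]$ with respect to $d\delta/\delta$. With $N_\eps:=M\log(1/t)$, this gives
$$
\int_{\delta_0e^{-N_\eps}}^{\delta_0}\xi(\delta)\,\frac{d\delta}\delta\le C\eps N_\eps\Per(f)\qquad\text{for every }\delta_0\in(0,1].
$$
If $N\ge N_\eps$, the interval $[\delta_0e^{-N},\delta_0]$ is covered by at most $2N/N_\eps$ intervals of this form. Since $\beta_J$ is nonincreasing in $J$, the left-hand side of \eqref{eq:main} is at most $C\eps\Per(f)$ whenever $N\ge N_\eps$ and $J\ge J_\eps$.

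By \eqref{eq:par}, both conditions hold for $\eps=C_1(N^{-1/8}+(\log J)^{-1/29})$ with a suitable universal $C_1$, provided this number is at most $1/2$. If it is larger, \eqref{eq:main} follows from the trivial bound $\E\beta_J(f_\delta)\le2\sqrt\delta\,\Per(f)$.
\end{proof}

\subsection{Talagrand's boundary}

We keep the parameters of Section~\ref{sec:mono}. The additional fact here is that the errors caused by influential coordinates are summable over all scales. They are controlled by the measure of the vertex boundary,
$$p(g):=\Prob(s_g>0).$$

\begin{proof}[Proof of Theorem~\ref{main2}]
We start with some elementary bounds. Clearly $|b(g)|_\infty\le p(g)$ and $|b(g)|\le\E|\nabla g|\le\Tal(g)$. Proposition~\ref{prop:known}(b) gives $I(\E g)\le\frac12\Tal(g)$, hence $\Var(g)\le\Tal(g)$.

Given $f$ and $x$, the sensitivity of $f_{A,x}$ at $x_A$ is a binomial variable with mean $\delta s_f(x)$. Therefore
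$$
\E\,\Tal(f_\delta)\le\sqrt\delta\,\Tal(f),\qquad\E\,p(f_\delta)\le\E\min\{1,\delta s_f\}.
$$
It follows that $\Per(f)\le\Tal(f)$, that
\begin{equation}\label{eq:a}
0\le a(\delta):=\frac{\E|b(f_\delta)|}{\sqrt\delta}\le\Tal(f),
\end{equation}
and that
\begin{equation}\label{eq:psum}
\int_0^1\frac{\E\,p(f_\delta)}{\sqrt\delta}\,\frac{d\delta}\delta\le\E\int_0^\infty\frac{\min\{1,\delta s_f\}}{\delta^{3/2}}\,d\delta=4\Tal(f).
\end{equation}

Next, we have
\begin{equation}\label{eq:b0}
\beta_0(g)\le\beta_J(g)+Jp(g).
\end{equation}
Indeed, let $H\in\mathcal H_J$ be closest to $g$, with junta set $K$. View the sections $g^z$ and $H^z$ as functions on $Q_S$. Then each $H^z$ is a halfspace, and $\E_z\|g^z-H^z\|_1=\beta_J(g)$. Resampling the coordinates in $K$ one at a time gives $\E_z\|g-g^z\|_1\le|K|p(g)$. This proves \eqref{eq:b0}.

We now introduce the defect
$$
d(g):=\frac1{\sqrt t}\,\E|b(g_t)|-|b(g)|+\frac{p(g)}{\sqrt t}.
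$$
By the second identity in \eqref{eq:grad}, Jensen's inequality and Lemma~\ref{lem:sample},
$$
\E|b(g_t)|\ge\E_A|b(g)_A|\ge\sqrt t\,|b(g)|-p(g).
$$
So $d(g)\ge0$. In addition,
$$
\frac{\E\,d(f_\delta)}{\sqrt\delta}=a(t\delta)-a(\delta)+\frac{\E\,p(f_\delta)}{\sqrt{t\delta}}.
$$
We integrate over $[r,1]$ with respect to $d\delta/\delta$ and let $r\downarrow0$. The first two terms telescope, so \eqref{eq:a} and \eqref{eq:psum} give
\begin{equation}\label{eq:dsum}
\int_0^1\frac{\E\,d(f_\delta)}{\sqrt\delta}\,\frac{d\delta}\delta\le\Bigl(\log\frac1t+\frac4{\sqrt t}\Bigr)\Tal(f)\le5J_\eps\Tal(f).
\end{equation}

From \eqref{eq:step} with $j=0$, together with \eqref{eq:Fb} and $1/\tau_0\le J_\eps$, we get
$$
c\,\eps^2\beta_{J_\eps}(g)\le d(g)+J_\eps\,p(g)+C\bigl(\Rem(g)+\eta\bigr).
$$
If $\mu(g)>\theta_0$, then $\eta\le2\Rem(g)$ by \eqref{eq:par2}. Otherwise we use \eqref{eq:tiny} instead. Since $d\ge0$, in both cases \eqref{eq:b0} yields
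$$
\eps^2\beta_0(g)\le C\bigl(d(g)+J_\eps\,p(g)+\Rem(g)\bigr).
$$
We apply this to $g=f_\delta$. By \eqref{eq:rem}, \eqref{eq:psum} and \eqref{eq:dsum}, for a universal $C_2\geq1$,
$$
\int_0^1\Bigl(\frac{\E\beta_0(f_\delta)}{\sqrt\delta}-C_2\eps\,\Tal(f)\Bigr)_+\frac{d\delta}\delta\le C\eps^{-2}J_\eps\,\Tal(f).
$$
Hence the set where $\E\beta_0(f_\delta)>2C_2\eps\sqrt\delta\,\Tal(f)$ has measure at most $C\eps^{-3}J_\eps$. Replacing $\eps$ by $\eps/(2C_2)$ and using \eqref{eq:par} completes the proof.
\end{proof}

\subsection{Arbitrary product spaces}

Let $(\Omega,\pi)=\prod_{i\in S}(\Omega_i,\pi_i)$ be a finite product of probability spaces, and let $E\subset\Omega$ be measurable. Let $\omega$ and $\omega'$ be independent points with law $\pi$. For $A\subset S$, let $\omega^A$ be obtained from $\omega$ by taking the coordinates in $A$ from $\omega'$. With $A$ a random set of density $\delta$, define
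\begin{gather*}
V_E(\delta):=\tfrac12\Prob\bigl(\chi_E(\omega)\ne\chi_E(\omega^A)\bigr),\qquad
\Per(E):=\sup_{0<\delta\le1}\frac{V_E(\delta)}{\sqrt\delta},\\
\Tal(E):=\E\sqrt{\#\{i:\ \chi_E(\omega)\ne\chi_E(\omega^{\{i\}})\}}.
\end{gather*}
The \emph{two-point blow-up} of $E$ at scale $\delta$ is the random Boolean function
$$
E_\delta(y):=\chi_E\bigl(\omega^{\{i\in A:\ y_i=-1\}}\bigr),\qquad y\in Q_A.
$$

\begin{theorem}\label{main3}
Theorems~\ref{main} and~\ref{main2} hold with $E_\delta$, $\Per(E)$ and $\Tal(E)$ in place of $f_\delta$, $\Per(f)$ and $\Tal(f)$. The constants do not depend on the spaces $(\Omega_i,\pi_i)$.
\end{theorem}

\begin{proof}
We use the standard symmetrization $f(x):=\chi_E(\omega^{\{i:\,x_i=-1\}})$, which is a random Boolean function on $Q_S$. Exchanging $\omega_i$ and $\omega_i'$ on any fixed set of indices preserves the law of $(\omega,\omega')$. Hence $f_\delta$ has the same law as $E_\delta$, and $\Tal(f)=\Tal(E)$. A resampled bit changes with probability $1/2$, so $V_f(\delta)=V_E(\delta/2)$ and $\Per(f)\le\Per(E)$. Both theorems were proved above for random $f$.
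\end{proof}

We do not claim a corresponding description of the full restriction of $\chi_E$ to $\prod_{i\in A}\Omega_i$.

\subsection{Examples}\label{sec:ex}

The first example is a Weierstrass-type perturbation of majority. It shows that the linear form and the junta may be both present at every scale. In particular, $\Tal$ cannot be replaced by $\Per$ in Theorem~\ref{main2}.

\begin{proposition}\label{prop:ex1}
For all integers $r\ge2$ and $J\ge1$ there is a Boolean function $f$ with $\Per(f)\le C$ and the following property. For every $\delta\in[4^{-r},1/4]$, with probability at least $c\sqrt\delta$, the restriction $f_\delta$ is at distance at least $c$ from every halfspace and from every Boolean function of $J$ coordinates.
\end{proposition}

\begin{proof}
For $1\le j\le r$, let $\chi_j$ be the product of a block of $4^j$ bits. The blocks are disjoint from each other and from $n$ further bits $x_1,\dots,x_n$. Here $n\ge4^r$ is large in terms of $r$ and $J$. Set
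$$
f:=\one\Bigl\{\frac1{\sqrt n}\sum_{i=1}^nx_i+Y>0\Bigr\},\qquad Y:=\sum_{j=1}^r2^{-j}\chi_j.
$$
Resampling the bits $x_i$ at rate $\delta$ changes $f$ with probability at most $C\sqrt\delta$, by Proposition~\ref{prop:known}(d). Resampling the blocks replaces $Y$ by some $Y'$, with either $Y'=Y$ or $|Y-Y'|\ge n^{-1/2}$. By Proposition~\ref{prop:known}(c), this changes $f$ with probability at most
$$
C\,\E|Y-Y'|\le C\sum_j2^{-j}\min\{1,\delta4^j\}\le C\sqrt\delta.
$$
So $\Per(f)\le C$.

Given $\delta$, choose $j\in\{2,\dots,r\}$ with $4^{-j}\le\delta\le4^{1-j}$. With probability at least $c$, the blocks $1,\dots,j-1$ contain no free bit, block $j$ contains at least two, and the number of free bits $x_i$ lies in $[\delta n/2,2\delta n]$. Given this, Proposition~\ref{prop:known}(c) shows that, with probability at least $c2^{-j}$, the contribution of the fixed bits $x_i$ and of the blocks $1,\dots,j-1$ lies in $[-2^{-j},2^{-j}]$. On this event
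$$
f_\delta=\one\{X+2^{-j}\chi_j+W>0\}.
$$
Here $X$, $\chi_j$ and $W$ are independent, $|W|\le2^{1-j}$, and $X$ is the normalized sum of the free bits $x_i$. The variable $X$ is nearly Gaussian, with variance comparable to $4^{-j}$.

After conditioning on any $J$ coordinates, the mean of $f_\delta$ remains in $[c,1-c]$ when $n$ is large. So $f_\delta$ is at distance at least $c$ from the functions of $J$ coordinates.

Let $i$ be a free bit of block $j$, and let $q(g)$ be the probability that flipping this bit changes $g$. Then $q(f_\delta)\ge c$. On the other hand $b_i(f_\delta)=0$, because $f_\delta$ is invariant under flipping two bits of the block. A halfspace $H$ is monotone in each coordinate, so $q(H)=2|b_i(H)|\le2\|f_\delta-H\|_1$. Therefore
\[
c\le q(f_\delta)\le q(H)+2\|f_\delta-H\|_1\le4\|f_\delta-H\|_1.\qedhere
\]
\end{proof}

The second example shows that the exceptional scales may have positive density. It also shows that an error $\eps$ in Theorem~\ref{main} requires $J\ge e^{c/\eps}$.

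\begin{proposition}\label{prop:ex2}
For every $J\ge2$ there are arbitrarily large $N$ and Boolean functions $f$ with $\Per(f)\le C$ such that
$$
\frac1N\int_{e^{-N}}^1\frac{\E\beta_J(f_\delta)}{\sqrt\delta}\,\frac{d\delta}\delta\ge\frac c{\log J}.
$$
\end{proposition}

\begin{proof}
Let $D$ be a large universal constant, and let $k=4^\ell$ be the least power of $4$ with $k\ge4DJ$. Fix $r\ge1$. For $j\in\{\ell,2\ell,\dots,r\ell\}$, let
$$
A_j:=\{z_1=\dots=z_{j-1}=1,\ z_j=-1\},\qquad G_j:=\one\Bigl\{\sum_{a=1}^k\chi_{j,a}>0\Bigr\}.
$$
The $\chi_{j,a}$ are products over blocks of $4^j$ bits, all disjoint from each other and from the bits $z_i$. The sets $A_j$ are disjoint and have measure $2^{-j}$. We set $f:=\sum_j\one_{A_j}G_j$.

Resampling at rate $\delta$ changes some $\one_{A_j}$ with probability at most $2\sum_jj2^{-j}\delta\le4\delta$. It resamples each $\chi_{j,a}$ independently, with probability at most $p_j:=\delta4^j$. By Proposition~\ref{prop:known}(d) and a union bound,
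$$
\frac{V_f(\delta)}{\sqrt\delta}\le C+C\sum_j\frac{\min\{1,\sqrt{p_j},kp_j\}}{\sqrt{p_j}}\le C.
$$
The last step holds because the numbers $\sqrt{p_j}$ form a geometric progression of ratio $\sqrt k$.

Now let $\delta\in[D4^{-j},2D4^{-j}]$. With probability $(1-\delta)^j2^{-j}\ge c\sqrt\delta$, the bits $z_1,\dots,z_j$ are fixed and lie in $A_j$. Then $f_\delta$ is a restriction of $G_j$.

By Chebyshev's inequality, a block of $G_j$ has fewer than two free bits with probability at most $2/D$. By Markov's inequality, the following two facts therefore hold together with probability at least $1/2$. There are at most $8k/D$ such blocks. The sum of the $\chi_{j,a}$ over the blocks with no free bit is at most $\sqrt{8k/D}$ in absolute value.

Assume all this, and let $H\in\mathcal H_J$ have junta set $K$. Call a block of $G_j$ \emph{good} if it has at least two free bits and does not meet $K$. At most $9k/D$ blocks are not good. We condition on all free bits outside the good blocks. Then $H$ becomes a halfspace $H'$, and $f_\delta$ becomes
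$$
G=\one\Bigl\{\sum_{a\ \mathrm{good}}\chi_{j,a}>-\zeta\Bigr\},
$$
where $\zeta$ is the sum over the other blocks. By Chebyshev's inequality, $|\zeta|\le9\sqrt{k/D}$ with probability at least $3/4$. In that case $|\E G-\frac12|\le C/\sqrt D\le\frac18$, if $D$ is large enough.

Since each good block has at least two free bits, $b(G)=0$. Projecting onto the affine functions and using Proposition~\ref{prop:known}(d), we get $\|G-H'\|_2\ge8^{-1/2}-\frac18$. Hence $\|f_\delta-H\|_1\ge c$.

We have shown that $\E\beta_J(f_\delta)\ge c\sqrt\delta$ on $r$ disjoint intervals, each of logarithmic length $\log2$. They are contained in $[e^{-N},1]$ for $N=r\ell\log4$. Since $\ell\le C\log J$ and $r$ is arbitrary, the proposition follows.
\end{proof}

\begin{remark}{\rm
The same construction shows that the exponent $1/2$ is critical. Let $0<\alpha<1/2$. Use all integers $j$ between a large constant and $r$, and blocks of $B_j=\lceil2^{j/\alpha}\rceil$ bits. Then, for every $k$,
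$$
V_f(\delta)\le C\delta+C\sum_j2^{-j}\min\{1,\sqrt{\delta B_j}\}\le C_\alpha\delta^\alpha.
$$
If $k\ge4DJ$, the second part of the proof gives $\E\beta_J(f_\delta)\ge c\,\delta^\alpha$ for $\delta\in[D/B_j,2D/B_j]$. These intervals fill a proportion of the scales that is bounded below independently of $J$. So \eqref{eq:main} has no analogue with $\delta^\alpha$ in place of $\sqrt\delta$.}
\end{remark}

\end{document}
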